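\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\BB}{\mathscr B}
\newcommand{\EE}{\mathscr E}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The fractional unstable obstacle problem and SQG patches]{Smooth free boundaries\\ for the fractional unstable obstacle problem\\ and for steady SQG patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s\in(0,1)$, we show that the free boundary of a minimizer of the unstable obstacle problem $(-\Delta)^su=\chi_{\{u>0\}}$ in dimension $n$ is smooth outside a closed set of dimension at most $n-3$, and smooth everywhere if $n=2$. The main tool is a regularity theory for sets whose Riesz potential is prescribed on their own boundary. It also shows that steady Lipschitz patches of the surface quasi-geostrophic equation have smooth boundary.
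\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Models of solid combustion and of composite membranes lead to the equation $-\Delta u=\chi_{\{u>0\}}$, known as the unstable obstacle problem. When the reaction takes place on the boundary of the medium one obtains the nonlocal equation $(-\Delta)^su=\chi_{\{u>0\}}$, whose variational theory was set up by Allen and Smit Vega Garcia in~\cite{AS}. To describe it, fix $n\ge2$ and $s\in(0,1)$, and put
$$\beta:=2s,\qquad K(x):=|x|^{\beta-n}.$$
Let $\BB_r$ be the half-ball of radius $r$ in $\R^n\times(0,\infty)$ centered at the origin. For a function $U(x,t)$ with trace $u:=U(\cdot,0)$, set
$$\EE(U,r):=\frac{c_0}2\int_{\BB_r}t^{1-\beta}|\nabla U|^2\,dx\,dt-\int_{B_r}u^+\,dx,$$
where $c_0>0$ is a normalizing constant. A function $U\in H^1(\BB_1,t^{1-\beta})$ is a \emph{minimizer} if it minimizes $\EE(\cdot,1)$ for its own values on the spherical part of $\partial\BB_1$. Its \emph{free boundary} is the set $\{u=0\}\subset B_1$.\footnote{The two-phase term $\lambda_+u^++\lambda_-u^-$, with $\lambda_++\lambda_->0$, reduces to $u^+$ if one adds a multiple of $t^\beta$ to $U$ and multiplies by a positive constant. Neither operation changes the free boundary.}

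For the Laplacian, Monneau and Weiss~\cite{MW} proved that the free boundary of a planar minimizer is analytic, although other solutions can have cross-shaped singularities~\cite{AW}. In the fractional case, the blow-up analysis of~\cite{AS} bounds the dimension of the singular set by $n-2$, in the present notation. The same paper examines certain symmetric singular solutions, which are found to be unstable if $s>1/2$ and stable if $s\le1/2$. A version of this free boundary problem with lower order terms is analyzed in~\cite{GLL}, in connection with fractional composite membranes.

To our knowledge, it has remained open whether minimizers can be singular in the plane, and whether the regular part of the free boundary is smooth. The second question is delicate for $s\le1/2$, because $|\nabla u|$ is then infinite on the free boundary. We answer both questions for every~$s$.\footnote{Throughout, $d:=n-1$, points of $\R^n$ are written $x=(x',x_n)$, and $B'_r$ is the ball of radius $r$ centered at the origin of $\R^d$. Sets are measurable and are identified if they differ by a null set. Accordingly, $\partial E$ consists of the points all of whose neighborhoods meet both $E$ and $\R^n\setminus E$ in positive measure.}

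\begin{theorem}\label{main}
Let $s\in(0,1)$ and let $U$ be a minimizer. Then $u$ is continuous in $B_1$, and there is a relatively closed set $\Sigma\subset\{u=0\}$ such that $\{u=0\}\setminus\Sigma$ is a $C^\infty$ hypersurface across which $u$ changes sign. The set $\Sigma$ is empty if $n=2$, and has Hausdorff dimension at most $n-3$ if $n\ge3$.
\end{theorem}

In particular, a planar solution with a singular point is never a minimizer, even if it is stable in the sense of~\cite{AS}. The proof also applies to maximizers of Riesz energies under a volume constraint.

\begin{theorem}\label{riesz}
Let $s\in(0,1)$, let $O\subset\R^n$ be a ball, let $f\in C^\infty(\overline O)$, and let $G\in C^\infty(\overline O\times\overline O)$ be symmetric. Suppose that $E\subset O$, with $0<|E|<|O|$, maximizes
$$\frac12\int_E\int_E\big(K(x-y)+G(x,y)\big)\,dx\,dy+\int_Ef$$
among the subsets of $O$ of the same measure. Then $\partial E\cap O$ is a $C^\infty$ hypersurface outside a relatively closed set, which is empty if $n=2$ and has dimension at most $n-3$ if $n\ge3$.
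\end{theorem}

For $n=2$, this is the local form of the energy principle for steady patches (see~\cite{Tu} for the Euler equation) of the generalized surface quasi-geostrophic equation
\begin{equation}\label{sqg}
\partial_t\vartheta+\nabla^\perp(-\Delta)^{-s}\vartheta\cdot\nabla\vartheta=0.
\end{equation}
The case $s=1/2$ is the SQG equation. Thus the boundary of an energy-maximizing patch is smooth inside the region to which the patch is confined.

Theorems~\ref{main} and~\ref{riesz} rest on two results that require no minimality. We say that a continuous function $u$ is a \emph{potential of $E$} in an open set $O$ if
$$u-K*\chi_{E\cap B}\in C^\infty(B)\qquad\text{for every ball }B\Subset O.$$

\begin{theorem}\label{boot}
Let $0\in\partial E$, and let $u$ be a potential of $E$ near $0$ which vanishes on $\partial E$. Assume one of the following:
\begin{itemize}
\item $s\le1/2$, and near $0$ the set $E$ is the subgraph of a Lipschitz function;
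\item $s>1/2$ and $\nabla u(0)\ne0$.
\end{itemize}
Then $\partial E$ is a $C^\infty$ hypersurface near $0$.
\end{theorem}

The range in the first alternative is sharp: for every $s>1/2$ there is an example with a corner (Section~\ref{sec:lip}).

A patch $\vartheta=\chi_D$ is a stationary, translating or rotating solution of~\eqref{sqg} when $K*\chi_D+Q$ is constant on each component of $\partial D$, where $Q$ is respectively zero, linear, or a multiple of $|x|^2$ (see for instance~\cite{GPSY}). Rotating patches close to a disk were constructed in~\cite{HH,CCG}, and their smoothness is proved in~\cite{CCG}. Theorem~\ref{boot} gives smoothness with no closeness assumption.

\begin{corollary}
Let $s\in(0,1/2]$. Every bounded stationary, translating or rotating patch of~\eqref{sqg} with Lipschitz boundary has $C^\infty$ boundary.
\end{corollary}

Hence the corners expected for limiting rotating patches of the Euler equation~\cite{Ov} cannot occur for SQG.

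In the second result the graph assumption is replaced by flatness. We call $E$ \emph{$\e$-flat in $B_r(x_0)$ with normal $\nu$}, where $|\nu|=1$, if $E$ and $\{(x-x_0)\cdot\nu<0\}$ agree in $B_r(x_0)\cap\{|(x-x_0)\cdot\nu|>\e r\}$.

\begin{theorem}\label{flat}
Let $s\le1/2$ and $M\ge1$. There are $0<\e_0<\rho_0<1/4$, depending only on $n$, $s$ and $M$, with the following property. Let $E\subset B_2$ and $f\in C^\infty(B_1)$, and suppose that $u:=K*\chi_E+f$ vanishes on $\partial E\cap B_1$. Assume that
$$|D^2f|\le M\quad\text{and}\quad|\nabla f+Ne_n|\le M\qquad\text{in }B_1,$$
where $N\ge0$ is arbitrary if $s=1/2$, and $N=0$ if $s<1/2$. If $E$ is $\e_0$-flat in $B_1$ with normal $e_n$, then in $B_{1/4}$ it is the subgraph of a $C^\infty$ function, and $u$ is strictly decreasing in $x_n$ in $B_{\rho_0}$.
\end{theorem}

Our starting point is the method by which Barrios, Figalli and Valdinoci~\cite{BFV} proved the smoothness of $C^{1,\alpha}$ nonlocal minimal surfaces. They split the kernel in two. The far part produces a smooth function of the point, however rough the set is, and the near part, written on the graph, is treated as a linear operator whose coefficients improve together with the solution. The condition $u=0$ on $\partial E$ has the same structure. However, the operator on the graph now has order $1-2s\in(-1,1)$, whereas the Schauder theory of~\cite{BFV} concerns orders in $(1,2)$. We replace that theory with a maximum principle, by tying the radius of the splitting to the step of a finite difference.

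The dyadic scheme behind Theorem~\ref{flat} is that of Caffarelli, Roquejoffre and Savin~\cite{CRS}, and the counterpart of Theorem~\ref{boot} for Lipschitz nonlocal minimal surfaces is due to Figalli and Valdinoci~\cite{FV}. Planar singularities are excluded by an explicit barrier in a single sector, combined with test functions of critical homogeneity, as in the stability analysis of cones in~\cite{DPW}.

Section~\ref{sec:two} contains the proofs of Theorems~\ref{boot} and~\ref{flat}. In Section~\ref{sec:three} we restate minimality as a property of the set $\{u>0\}$ and deduce Theorems~\ref{main} and~\ref{riesz}.

\section{Proof of Theorems \ref{boot} and \ref{flat}}\label{sec:two}

We first show that $C^{1,\alpha}$ boundaries are smooth, and then that flat or Lipschitz boundaries are $C^{1,\alpha}$.

\subsection{Toolbox}

This subsection gathers some elementary or known facts. The argument itself begins in Section~\ref{sec:graph}.

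\subsubsection{Rescaled potentials}

The functions $K*\varphi$ with $|\varphi|\le\chi_{B_R}$ are uniformly bounded in $C^{0,\beta}$ if $\beta<1$, in every $C^{0,\kappa}$ with $\kappa<1$ if $\beta=1$, and in $C^{1,\beta-1}$ if $\beta>1$. Every potential has the same regularity locally.

Given a potential $u$ of $E$ in $O$, set
$$E_{x_0,r}:=\frac{E-x_0}r,\qquad u_{x_0,r}(x):=\frac{u(x_0+rx)}{r^\beta}.$$
If $B_{2\rho}(x_0)\subset O$, $j>\beta$ is an integer and $x\in B_R$, then as $r\to0$
\begin{equation}\label{tail}
D^j\big(u_{x_0,r}-K*\chi_{E_{x_0,r}\cap B_R}\big)(x)=\int_{E_{x_0,r}\cap(B_{\rho/r}\setminus B_R)}D^jK(x-y)\,dy+O(r^{j-\beta}).
\end{equation}
Hence there is $M_0=M_0(n,s)\ge1$ such that, for small $r$ and locally uniformly in $x_0$, the function $f:=u_{x_0,r}-K*\chi_{E_{x_0,r}\cap B_2}$ satisfies
\begin{equation}\label{M0}
|D^2f|\le M_0\ \text{ in }B_1,\qquad\text{and also }\ |\nabla f|\le M_0\ \text{ in }B_1\ \text{ if }\beta<1.
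\end{equation}

\subsubsection{Finite differences}

Let $\delta_hV:=V(\cdot+h)-V$. For non-integer $\kappa>0$ we write $C^\kappa$ for the usual H\"older space. A function $V\in C^\kappa(\R^d)$ satisfies $|\delta_h^iV|\le C|h|^{\min\{i,\kappa\}}$. Conversely, if $V$ is continuous and $|\delta_h^mV|\le C|h|^\kappa$ in a ball, for all small $h$ and some integer $m>\kappa$, then $V$ is locally $C^\kappa$ in that ball.

\begin{lemma}\label{chain}
Let $m\ge2$, let $V:\R^d\to\R^k$ satisfy $|\delta_h^iV|\le M_i$ for $1\le i\le m$, and let $\Phi$ be smooth in the ball $B$ of center $V(x)$ and radius $C_mM_1$. Then
$$\delta_h^m(\Phi\circ V)(x)=A\cdot\delta_h^mV(x)+e,$$
where $A$ is an average of values of $\nabla\Phi$ in $B$ and
$$|e|\le C_m\sum_{l=2}^m\ \sup_B|D^l\Phi|\sum_{\substack{i_1+\dots+i_l=m\\ i_j\ge1}}M_{i_1}\cdots M_{i_l}.$$
\end{lemma}

\begin{proof}
The polynomial $P(t):=\sum_{j=0}^m\binom tj\delta_h^jV(x)$ equals $V(x+th)$ for $t=0,\dots,m$. Therefore
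$$\delta_h^m(\Phi\circ V)(x)=\int_{[0,1]^m}(\Phi\circ P)^{(m)}(t_1+\dots+t_m)\,dt_1\cdots dt_m.$$
On $[0,m]$ we have $|P^{(i)}|\le C_mM_i$ and $P^{(m)}=\delta_h^mV(x)$. The chain rule gives the result.
\end{proof}

\subsubsection{Operators of order less than one}

Let $\sigma\in(0,1)$ and
$$Lv(x'):=\int_{\R^d}\frac{v(x'+z)-v(x')}{|z|^{d+\sigma}}\,dz.$$
We use two known properties of this multiple of the fractional Laplacian.
\begin{itemize}
\item[(L1)] The function $b(x'):=(\frac1{16}-|x'|^2)^{\sigma/2-1}$, extended by zero outside $B'_{1/4}$, satisfies $Lb=0$ in $B'_{1/4}$ (see~\cite{Ab}).
\item[(L2)] Given $w\in L^\infty(\R^d)$ and $g_0\in C^{0,1}(B'_{1/2})$, the Poisson kernel and the Green function of the ball provide $h$ with $Lh=g_0$ in $B'_{1/4}$ and $h=w$ outside. Its $L^\infty$ norm, and its $C^{1,\sigma/2}$ norm on each compact subset of $B'_{1/4}$, are at most $C(\|w\|_{L^\infty}+\|g_0\|_{C^{0,1}})$ (see~\cite{FR}).
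\end{itemize}

The next estimate is proved by the argument of Silvestre~\cite{Si}. We recall it to show that no symmetry of the kernel is needed.

\begin{lemma}\label{holder}
Let $0\le a(x',z)\le1$, with $a\ge\lambda>0$ for $|z|\le2$, and let $L_a$ be obtained from $L$ by inserting the factor $a(x',z)$ in the integral. If $v$ is bounded and Lipschitz and $|L_av|\le1$ in $B'_1$, then $\|v\|_{C^\alpha(B'_{1/2})}\le C(1+\|v\|_{L^\infty})$, where $\alpha,C>0$ depend only on $d$, $\sigma$ and $\lambda$.
\end{lemma}

\begin{proof}
Suppose that $|L_av|\le\tau$ and $v\le1$ in $B'_1$, that $v\le2|2x'|^\alpha-1$ outside $B'_1$, and that $v\le0$ on at least half of $B'_1$. We claim that $v\le1-\tau$ in $B'_{1/2}$ whenever $\tau$ and $\alpha$ are small. Let $\xi$ be a cut-off function equal to $1$ in $B'_{1/2}$ and supported in $B'_{3/4}$. If the claim fails, the maximum of $v+\tau\xi$ in $B'_1$ exceeds $1$ and is attained at some $x'_0\in B'_{3/4}$. Since $\sigma<1$ we have $|L_a\xi|\le C$, and so
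$$-C\tau\le L_a(v+\tau\xi)(x'_0)\le-c\lambda+\int_{|y'|>1}\frac{2(|2y'|^\alpha-1)}{|y'-x_0'|^{d+\sigma}}\,dy'.$$
This is false for small $\tau$ and $\alpha$. Now decrease $\alpha$ so that $\alpha<\sigma$ and $2-\tau\le2^{1-\alpha}$. Applying the claim inductively to normalized rescalings of $\pm v$, we find that the oscillation of $v$ in balls of radius $2^{-k}$ centered in $B'_{1/2}$ is at most $C2^{-k\alpha}(1+\|v\|_{L^\infty})$.
\end{proof}

\subsection{The equation on a graph}\label{sec:graph}

Let $u$ be a potential of $E$ near $0$ which vanishes on $\partial E$. Suppose that $E=\{x_n<w(x')\}$ near $0$, where $w$ is Lipschitz in $\R^d$ and $w(0)=0$. In this subsection and the next, $x$ stays near $0$ and the constants may depend on $u$ and $E$.

We split the kernel as in~\cite[Section 3]{BFV}. Fix an even cut-off function $\zeta\in C_c^\infty((-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Let $\Lambda:=2(1+\|\nabla w\|_{L^\infty})$ and, for small $R>0$,
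\begin{gather*}
\eta_R(z):=\zeta(|z'|/R)\,\zeta\big(z_n/(\Lambda R)\big),\\
\Psi_R(x):=u(x)-\int_{\R^n}\Big(\chi_E(y)-\frac12\Big)(\eta_RK)(x-y)\,dy.
\end{gather*}
Up to a constant and a fixed smooth function, $\Psi_R$ equals $((1-\eta_R)K)*\chi_{E\cap B}$ for a fixed ball $B$. Hence it is smooth, and
\begin{equation}\label{far}
|D^l\Psi_R|\le C_lR^{\beta-l}\qquad\text{for }l\ge2.
\end{equation}
By symmetry, the number $\frac12$ in the integral can be replaced by $\chi_{\{y_n<x_n\}}$. Taking $x=(x',w(x'))$ and integrating in $y_n$, we turn the condition $u(x)=0$ into
\begin{equation}\label{graph}
\int_{\R^d}F\big(q(x',z)\big)\,\frac{\zeta(|z|/R)}{|z|^{d-\beta}}\,dz+\Psi_R(x',w(x'))=0,
\end{equation}
where
$$q(x',z):=\frac{w(x'+z)-w(x')}{|z|},\qquad F(t):=\int_0^t(1+\tau^2)^{\frac{\beta-n}2}\,d\tau.$$

We also need the sign of $\partial_n\Psi_R$. Integrating in $y_n$ over a small fixed cylinder with base $B'_\rho$ gives
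$$-\partial_n\Psi_R(x)=\int_{B'_\rho}\big((1-\eta_R)K\big)\big(x'-y',x_n-w(y')\big)\,dy'+O(1).$$
For $x\notin\partial E$ the same formula holds for $u$, with kernel $K$. Consequently, if $\beta\le1$ and $R$ is small,
\begin{align}
-\partial_n\Psi_R(x)&\ge c\int_R^{\rho/2}t^{\beta-2}\,dt-C\ge cR^{\beta-1}&&\text{if }{\rm dist}(x,\partial E)\le R,\label{mass}\\
-\partial_nu(x)&\ge c\int_{|x|}^{\rho}t^{\beta-2}\,dt-C&&\text{if }x\notin\partial E.\label{mono}
\end{align}
The right hand side of~\eqref{mono} tends to $+\infty$ as $x\to0$. If $\beta>1$, we have instead $|\nabla\Psi_R-\nabla u|\le CR^{\beta-1}$.

\subsection{The bootstrap}

\begin{proposition}\label{smooth}
In the setting of Section~\ref{sec:graph}, assume that $w$ is $C^{1,\alpha}$ near $0$ for some $\alpha\in(0,1)$. If $\beta>1$, assume also that $\partial_nu(0)\ne0$. Then $w$ is $C^\infty$ near $0$.
\end{proposition}

\begin{proof}
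If $\beta>1$ we may suppose that $\alpha\le\beta-1$. We show that if $w\in C^{1+\kappa}$ near $0$ for a non-integer $\kappa\ge\alpha$, then for some integer $m>2+\kappa$
\begin{equation}\label{gain}
|\delta_h^mw|\le C|h|^{1+\kappa+\alpha/2}\qquad\text{near }0,\text{ for all small }h.
\end{equation}
By iteration, $w$ is then $C^k$ near $0$ for every $k$. The hypotheses also hold at the nearby points of the graph, so this suffices.

After a modification away from $0$, we have $w\in C^{1+\kappa}(\R^d)$. Choose $m$ with $m\alpha/2\ge2+\kappa$, and set
$$v:=\delta_h^mw,\qquad R:=|h|^{1-\alpha/2}.$$
Note that $|v|\le C|h|^{1+\kappa}$ and $|h|/R=|h|^{\alpha/2}$. We apply $\delta_h^m$ to~\eqref{graph}, with this value of $R$, and use Lemma~\ref{chain} on both terms.

Since $q$ is an average of $\nabla w\cdot z/|z|$, we have $|\delta_h^iq|\le C|h|^{\min\{i,\kappa\}}$ uniformly in $z$. Each product in Lemma~\ref{chain} is then at most $C|h|^{\kappa+\alpha}$ if some $i_j>\kappa$, and at most $C|h|^m$ otherwise. Thus
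$$\delta_h^mF(q)=a(x',z)\,\frac{v(x'+z)-v(x')}{|z|}+O(|h|^{\kappa+\alpha}),\qquad0\le a\le1.$$
After integration in $z$, the error is at most $CR^\beta|h|^{\kappa+\alpha}=CR^{\beta-1}|h|^{1+\kappa+\alpha/2}$.

For the second term we take $V(x'):=(x',w(x'))$ and $M_i:=C|h|^{\min\{i,1+\kappa\}}$. By~\eqref{far}, an error term with $l\ge2$ factors is at most
$$CR^{\beta-1}|h|^{1+\kappa}(|h|/R)^{l-1}\quad\text{if some }i_j>1+\kappa,\qquad CR^\beta(|h|/R)^m\quad\text{otherwise.}$$
Altogether, near $0$,
\begin{equation}\label{lin}
A(x')v(x')-\int_{\R^d}\big(v(x'+z)-v(x')\big)\frac{a(x',z)\zeta(|z|/R)}{|z|^{d+1-\beta}}\,dz=O\big(R^{\beta-1}|h|^{1+\kappa+\alpha/2}\big).
\end{equation}
Here $A(x')$ is an average of values of $-\partial_n\Psi_R$ within distance $C|h|\le R$ of $V(x')$.

If $\beta>1$, then $|A|\ge c$, while the integral in~\eqref{lin} is bounded by $CR^{\beta-1}|h|^{1+\kappa}\le C|h|^{1+\kappa+\alpha/2}$. This gives~\eqref{gain}.

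If $\beta\le1$, then $A\ge cR^{\beta-1}$ by~\eqref{mass}. Let $\xi$ be a fixed cut-off function, equal to $1$ near $0$ and supported where~\eqref{lin} holds. Let $x'$ be a maximum point of $\xi|v|$. Changing the sign of $v$ if needed, suppose that $v(x')\ge0$. Then
$$\xi(x')\big(v(x'+z)-v(x')\big)\le\big(\xi(x')-\xi(x'+z)\big)v(x'+z)\le C|z|\,|h|^{1+\kappa}.$$
Multiplying~\eqref{lin} by $\xi(x')R^{1-\beta}$, we get $\xi(x')v(x')\le CR|h|^{1+\kappa}+C|h|^{1+\kappa+\alpha/2}$. Since $R\le|h|^{\alpha/2}$, this proves~\eqref{gain}.
\end{proof}

\subsection{Improvement of flatness and proof of Theorem \ref{flat}}

Let $\Pi:=\{x_n<0\}$. If $\beta<1$, we set $\sigma:=1-\beta$ and, when $E\triangle\Pi$ lies in a horizontal strip,
$$H_E(x):=\int_{\R^n}\big(\chi_E(y)-\chi_{\{y_n<x_n\}}\big)K(x-y)\,dy.$$
The integral converges absolutely because $n-\beta=d+\sigma$. In the next lemma the barrier $b$, which blows up at $\partial B'_{1/4}$, takes the place of the Harnack inequality of~\cite{CRS}.

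\begin{lemma}\label{linear}
Let $\beta<1$, $M\ge1$ and $\tau\in(0,1)$. Suppose that $E\triangle\Pi\subset\{|x_n|\le\e\}$ and that $H_E=g$ on $\partial E\cap B_{1/2}$, where $g$ is $M\e$-Lipschitz in $B_{1/2}$. If $\e$ is small in terms of $n,s,M,\tau$, there is $h$ with $\|h\|_{C^{1,\sigma/2}(B'_{1/8})}\le C$ such that
$$\{x_n<\e(h(x')-C\tau)\}\subset E\subset\{x_n\le\e(h(x')+C\tau)\}\qquad\text{in }B'_{1/8}\times\R.$$
The constant $C$ depends only on $n$, $s$ and $M$.
\end{lemma}

\begin{proof}
Write $B':=B'_{1/4}$ and $w(y'):=\e^{-1}\int_\R(\chi_E-\chi_\Pi)(y',t)\,dt$, so that $|w|\le1$. Let $\phi\in C^1(B')\cap L^1(B')$, extended as $w$ outside $B'$. Suppose that $E\subset\{y_n\le\e\phi(y')\}$ in $B'\times\R$, and that $x=(x',\e\phi(x'))\in\partial E$ for some $x'\in B'$. We claim that, for $r<{\rm dist}(x',\partial B')$,
\begin{equation}\label{touch}
\e^{-1}H_E(x)\le L\phi(x')+Cr^{1-\sigma}\sup_{|y'-x'|<r}|\nabla\phi|+C\e^2r^{-2-\sigma}.
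\end{equation}
Indeed, the integrand of $H_E(x)$ vanishes for $|y_n|>\e$. Where it does not vanish and $|y'-x'|>r$, we have $K(x-y)=|x'-y'|^{-d-\sigma}(1+O(\e^2r^{-2}))$. This region therefore contributes to $\e^{-1}H_E(x)$ the amount
$$\int_{|y'-x'|>r}\frac{w(y')-\phi(x')}{|x'-y'|^{d+\sigma}}\,dy'+O(\e^2r^{-2-\sigma}),$$
and $w\le\phi$. The remaining region contributes at most the integral of $|\phi(y')-\phi(x')|\,|x'-y'|^{-d-\sigma}$ over $|y'-x'|<r$. This proves~\eqref{touch}.

Take first $\phi=b+\mu$ in $B'$, where $\mu$ is the least constant for which $E$ lies below the graph of $\e\phi$. There is a contact point, and it satisfies $b(x')\le b(0)+2$, so $x'$ lies in a fixed compact subset of $B'$. By~\eqref{touch}, $g\le C\e$ at this point. Touching from below gives a point where $g\ge-C\e$. Hence $g_0:=\e^{-1}g(\cdot,0)$ is bounded in $C^{0,1}(B'_{1/2})$. Let $h$ be the function given by (L2).

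Now take $\phi=h+\tau b+\mu$ in $B'$, again with the least possible $\mu$, and suppose that $\mu>0$. At a contact point we have $\tau b(x')\le C$, so $x'$ lies in a compact subset of $B'$ determined by $\tau$. The extension of $\phi$ is $h+\tau b+\mu\chi_{B'}$, and (L1) gives $L\phi(x')\le g_0(x')-c\mu$. With $r=\sqrt\e$, inequality~\eqref{touch} becomes
$$g_0(x')-M\e\le g_0(x')-c\mu+C_\tau\e^{(1-\sigma)/2}.$$
Thus $\mu\le\tau$ for small $\e$, which gives the second inclusion. The first one is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We choose in turn a small $\alpha>0$, an integer $m\ge2$ and a large integer $k_0$, and we take $2\e_0\le2^{-k_0(1+\alpha)}$. Fix $x_0\in\partial E\cap B_{1/2}$. We claim that for every $j\ge1$
\begin{equation}\label{dyadic}
E\text{ is $2^{-j\alpha}$-flat in $B_{2^{-j}}(x_0)$, with some normal }\nu_j.
\end{equation}
For $j\le k_0$ this holds with $\nu_j=e_n$. Assume it for $j\le k$, where $k\ge k_0$. Comparing consecutive scales gives $|\nu_{j+1}-\nu_j|\le C2^{-j\alpha}$.

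Set $r:=2^{-(k+1-m)}$ and $\e:=r^\alpha$. Choose coordinates in which $x_0=0$ and $\nu_{k+1-m}=e_n$. The original vertical direction, which we now call $e$, satisfies $e\cdot e_n\ge0$ if $k_0$ is large. For $r\le\rho\le1/2$, the set $(E\triangle\Pi)\cap B_\rho$ has measure at most $C_\alpha\rho^{n+\alpha}$. Write
$$u=K*\chi_{\Pi\cap B_{1/2}}+u_1+u_2+f_1,$$
where $f_1:=f+K*\chi_{E\setminus B_{1/2}}$ and
$$u_1:=K*\big((\chi_E-\chi_\Pi)\chi_{B_r}\big),\qquad u_2:=K*\big((\chi_E-\chi_\Pi)\chi_{B_{1/2}\setminus B_r}\big).$$
Summing over dyadic radii $\rho\in[r,1/2]$, we obtain
\begin{equation}\label{u2}
|D^iu_2|\le C_\alpha\sum_\rho\rho^{\alpha+\beta-i}\qquad\text{in }B_{r/2},\quad i=1,2.
\end{equation}
Moreover, by the divergence theorem, in $B_{1/4}\setminus\partial\Pi$ we have
\begin{equation}\label{half}
\nabla(K*\chi_{\Pi\cap B_{1/2}})(x)=-e_n\int_{B'_1}(|z|^2+x_n^2)^{\frac{\beta-n}2}\,dz+X(x),
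\end{equation}
where $X$ is a fixed vector field, smooth in $\overline{B_{1/4}}$.

\smallskip
\emph{The case $\beta<1$.} Take $\alpha:=\sigma/4$ and $\tilde E:=(E\cap B_r)\cup(\Pi\setminus B_r)$, so that $H_{\tilde E}=H_\Pi+u_1$. By~\eqref{half}, the function $K*\chi_{\Pi\cap B_{1/2}}-H_\Pi$ is Lipschitz in $B_{1/4}$. Together with~\eqref{u2}, this shows that $H_{\tilde E}$ agrees on $\partial\tilde E\cap B_{r/2}$ with a function whose Lipschitz constant is at most $C\e r^{\beta-1}$. Here $C$ does not depend on $m$ or $k$.

We can thus apply Lemma~\ref{linear} to $\tilde E/r$. Since $0\in\partial E$, we have $|h(0)|\le C\tau$. Hence, for $m\ge3$, the set $E/r$ differs in $B_{2^{-m}}$ from $\{x_n<\e\nabla h(0)\cdot x'\}$ only within distance $C\e(\tau+2^{-m(1+\sigma/2)})$ of the boundary of this half-space. Choose $m$ and then $\tau$ so that this distance is at most $\e2^{-m(1+\alpha)}$. Finally choose $k_0$ so large that the lemma applies. This gives~\eqref{dyadic} for $j=k+1$.

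\smallskip
\emph{The case $\beta=1$.} Take $m=2$. The integral in~\eqref{half} is even in $x_n$, and its derivative is $-c_n/x_n$ plus a smooth function, with $c_n>0$. So $K*\chi_{\Pi\cap B_{1/2}}$ equals $c_nx_n\log|x_n|$ plus a smooth function. Integrating over the strip $\{|y_n|\le\e r\}$ gives $|u_1|\le C_n\e r\log(1/\e)$ in $B_r$. By~\eqref{u2}, $|\nabla u_2|\le C_\alpha$ and $|D^2u_2|\le C_\alpha\e/r$ in $B_{r/2}$.

For $x\in\partial E\cap B_{r/4}$ we have $|x_n|\le\e r$, and therefore $x_n\log|x_n|=x_n\log(\e r)+O(\e r)$. We expand the smooth terms to first order in the identity $u(x)=u(0)$, and find
$$|P\cdot x|\le C_n\,\e r\,\alpha\log(1/r)+C_{\alpha,M}\,\e r,$$
where the vector $P$ is independent of $x$ and
$$\Big|P-c_n\log\frac1{\e r}\,e_n-Ne\Big|\le C_{\alpha,M}.$$
Since $Ne\cdot e_n\ge0$, we have $|P|\ge\frac{c_n}2\log(1/r)$ for small $r$. Choosing $\alpha=\alpha(n)$ small and then $k_0$ large, we get
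$$\partial E\cap B_{r/4}\subset\big\{|P\cdot x|\le|P|\,\e r/16\big\}.$$
Each of the two components of $B_{r/4}$ outside this slab lies in $E$ or in its complement. As $E$ is $\e$-flat in $B_r$ with $\e$ small, there is one of each kind. This gives~\eqref{dyadic} for $j=k+1$.

\smallskip
\emph{Conclusion.} We return to the original coordinates. By~\eqref{dyadic}, the normals converge to some $\nu(x_0)$ with $|\nu(x_0)-e_n|\le C2^{-k_0\alpha}$, and
$$|(y-x_0)\cdot\nu(x_0)|\le C|y-x_0|^{1+\alpha}\qquad\text{for }x_0,y\in\partial E\cap B_{1/2}.$$
Use this if $|y-x_0|\le2^{-k_0}$, and $\e_0$-flatness otherwise. For large $k_0$ it follows that $|(y-x_0)\cdot e_n|\le|y-x_0|/2$. Hence $E$ is, in $B_{1/2}\cap\{|x'|<1/3\}$, the subgraph of a $1$-Lipschitz function $w$. The last display shows that $w\in C^{1,\alpha}$, and Proposition~\ref{smooth} shows that $w\in C^\infty$.

Finally, \eqref{mono} holds around the point $(0,w(0))$ with constants depending only on $n,s,M$, because the term containing $N$ has the favorable sign. Since $|w(0)|\le\e_0$, this gives the monotonicity in a ball $B_{\rho_0}$, after decreasing $\e_0$.
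\end{proof}

Suppose now that a potential $u$ of $E$ satisfies the sign condition
\begin{equation}\label{sign}
u\ge0\ \text{ a.e. in }E,\qquad u\le0\ \text{ a.e. outside }E.
\end{equation}
Then $u=0$ on $\partial E$, and Theorem~\ref{flat} takes the following form.

\begin{lemma}\label{crit}
Let $\beta\le1$. There are $N_0,\e_1>0$, depending only on $n$ and $s$, with the following property. Assume~\eqref{sign}, let $u(x_0)=0$, and let $r$ be so small that~\eqref{M0} holds. Suppose that either
\begin{itemize}
\item[(a)] $\beta=1$ and $\sup_{B_1}|u_{x_0,r}|\ge N_0$, or
\item[(b)] $E$ is $\e_1$-flat in $B_r(x_0)$.
\end{itemize}
Then near $x_0$ the set $\{u=0\}$ is a $C^\infty$ hypersurface across which $u$ changes sign.
\end{lemma}

\begin{proof}
Let $f$ be as in~\eqref{M0}. Then $|u_{x_0,r}(x)-\nabla f(0)\cdot x|\le C$ in $B_1$. In case (a), rotate so that $\nabla f(0)=-Ne_n$ with $N\ge N_0-C$. By~\eqref{sign}, $E_{x_0,r}$ is $C/N$-flat in $B_1$ with normal $e_n$. So Theorem~\ref{flat} applies with $M=M_0$ if $N_0$ is large.

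In case (b) we may assume that (a) fails. Then $|\nabla f|\le N_0+C$ in $B_1$, and the theorem applies with $N=0$ if $\e_1$ is small. In both cases $u_{x_0,r}$ is strictly monotone in $B_{\rho_0}$. Hence the graph passes through the origin, and near the origin it is the whole zero set.
\end{proof}

\subsection{Proof of Theorem \ref{boot}}\label{sec:lip}

If $\beta>1$, then $\{u=0\}$ is a $C^{1,\beta-1}$ hypersurface near $0$. It contains $\partial E$, and $0\in\partial E$, so $E$ is one of its two sides. Proposition~\ref{smooth} applies.

If $\beta=1$, then~\eqref{mono} shows that~\eqref{sign} holds near $0$ and that $u(-re_n)/r\to+\infty$ as $r\to0$. We conclude by Lemma~\ref{crit}(a).

If $\beta<1$, fix a small $R$ and let $v:=\delta_hw/|h|$, which is bounded independently of $h$. Subtracting~\eqref{graph} at $x'$ from~\eqref{graph} at $x'+h$ gives, near $0$,
$$\left|\int_{\R^d}\big(v(x'+z)-v(x')\big)\frac{a(x',z)\zeta(|z|/R)}{|z|^{d+\sigma}}\,dz\right|\le C.$$
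Here $a$ is an average of values of $F'$ on a bounded interval, so $0<\lambda\le a\le1$. After rescaling, Lemma~\ref{holder} bounds $v$ in $C^\alpha$ near $0$, uniformly in $h$. Thus $w\in C^{1,\alpha}$ near $0$, and Proposition~\ref{smooth} completes the proof.\qed

\medskip
We now give the example announced after Theorem~\ref{boot}. Let $n=2$ and $\beta>1$. Let $S$ be a sector of opening $\omega\in(0,\pi/2]$, whose sides have directions $\xi_1,\xi_2$ and outer normals $\nu_1,\nu_2$. The function
$$u(x):=\int_S\big(K(x-y)-K(y)+x\cdot\nabla K(y)\big)\,dy$$
is a potential of $S$ and is homogeneous of degree $\beta$. The divergence theorem gives $\nabla u(x)=-\sum_j\nu_j\int_0^\infty(K(x-t\xi_j)-t^{\beta-2})\,dt$. Hence
$$\beta u(\xi_1)=\beta u(\xi_2)=\sin\omega\int_0^\infty\big(|\xi_1-t\xi_2|^{\beta-2}-t^{\beta-2}\big)\,dt.$$
The last integral is negative for $\omega=\pi/2$ and tends to $1/(\beta-1)$ as $\omega\to0$. So $u$ vanishes on $\partial S$ for some $\omega\in(0,\pi/2)$.

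\section{Proof of Theorems \ref{main} and \ref{riesz}}\label{sec:three}

We reduce both theorems to one statement about pairs $(E,u)$. That statement follows from Lemma~\ref{crit} and a classification of homogeneous minimizers in the plane.

\subsection{Minimality in terms of the set}

Let
$$D(\varphi):=\iint\varphi(x)\varphi(y)K(x-y)\,dx\,dy.$$
This form is positive definite. For each $R$ it is also weakly-$*$ continuous on $\{|\varphi|\le\chi_{B_R}\}$, since $K$ is locally integrable.

We call $(E,u)$ an \emph{almost minimal pair} in $O$ if $u$ is a potential of $E$ in $O$, the sign condition~\eqref{sign} holds in $O$, and for every $x_0\in O$
\begin{equation}\label{almost}
\sup\Big\{\int\varphi u+\frac12D(\varphi)\ :\ \varphi=\chi_{E'}-\chi_E,\ \ E'\triangle E\subset B_r(x_0)\Big\}=o(r^{n+\beta})
\end{equation}
as $r\to0$.

Let $\mathscr H$ be the completion of $C_c^\infty(\R^n\times[0,\infty))$ for the scalar product $\langle\Phi,\Psi\rangle:=c_0\int t^{1-\beta}\nabla\Phi\cdot\nabla\Psi$. For bounded $\varphi$ with compact support, set
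$$\Phi_\varphi(x,t):=\int_{\R^n}\varphi(y)\big(|x-y|^2+t^2\big)^{\frac{\beta-n}2}\,dy.$$
The kernel here is the fundamental solution of ${\rm div}(t^{1-\beta}\nabla\,\cdot\,)$, see~\cite{CS}. Thus $\Phi_\varphi\in\mathscr H$, and we can fix $c_0$ so that $\langle\Phi_\varphi,\Phi\rangle=\int\varphi\,\Phi(\cdot,0)$ for all $\Phi\in\mathscr H$. This is no restriction, because multiplying $U$ by a constant changes $c_0$. With this choice,
\begin{equation}\label{dual}
\int\varphi\,\Phi(\cdot,0)-\frac12\|\Phi\|^2=\frac12D(\varphi)-\frac12\|\Phi-\Phi_\varphi\|^2.
\end{equation}
Identity~\eqref{dual} allows us to pass between functions and sets, in the manner of Toland's duality~\cite{To}.

\begin{lemma}\label{pairs}
If $U$ is a minimizer, then $(\{u>0\},u)$ is an almost minimal pair in $B_1$. If $E$ is as in Theorem~\ref{riesz}, then $(E,u)$ is an almost minimal pair in $O$ for some $u$.
\end{lemma}

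\begin{proof}
Let $U$ be a minimizer and $E:=\{u>0\}$. Let $\Phi$ be a test function vanishing near the spherical part of $\partial\BB_1$. Let $E'\subset B_1$ and $\varphi:=\chi_{E'}-\chi_E$. Since $(u+\Phi)^+\ge\chi_{E'}(u+\Phi)$ on $\{t=0\}$, minimality gives
$$0\le\langle U,\Phi\rangle-\int_E\Phi(\cdot,0)+\frac12\|\Phi\|^2-\int\varphi\,\big(u+\Phi(\cdot,0)\big).$$
Taking $E'=E$ and multiplying $\Phi$ by small constants, we find $\langle U,\Phi\rangle=\int_E\Phi(\cdot,0)$. So, near each point of a ball $B\Subset B_1$, the function $U-\Phi_{\chi_{E\cap B}}$ solves the homogeneous Neumann problem. Difference quotients in $x$ and the Caccioppoli inequality show that its trace is smooth. Hence $u$ is a potential of $E$.

By~\eqref{dual}, the inequality above now reads
$$\int\varphi u+\frac12D(\varphi)\le\frac12\|\Phi-\Phi_\varphi\|^2.$$
The set $\{\Phi_\varphi:|\varphi|\le\chi_{B_1}\}$ is compact in $\mathscr H$. So it can be approximated to any precision by test functions supported in one large ball. Rescaling by $r$ gives~\eqref{almost}.

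Let now $E$ be as in Theorem~\ref{riesz}, and set $u_0:=K*\chi_E+\int_EG(\cdot,y)\,dy+f$. If $\varphi=\chi_{E'}-\chi_E$ with $E'\subset O$ and $\int\varphi=0$, maximality gives
\begin{equation}\label{swap}
\int\varphi u_0+\frac12D(\varphi)\le C\Big(\int|\varphi|\Big)^2.
\end{equation}
Exchanging small subsets of $E$ and $O\setminus E$, we see that $u:=u_0-c$ satisfies~\eqref{sign} for some constant $c$. We may replace $u_0$ by $u$ in~\eqref{swap}.

It remains to remove the constraint $\int\varphi=0$. Fix $x_0\in O$ and a small $\rho$ such that $O':=O\setminus\overline{B_\rho(x_0)}$ is connected and meets both $E$ and $O\setminus E$ in positive measure. Fix $\kappa$ with $\beta/2<\kappa<\min\{\beta,1\}$, so that $u$ is locally $C^{0,\kappa}$. We claim that for each small $\mu>0$ there is $A\subset E\cap O'$ with $|A|=\mu$ and $|u|\le C\mu^\kappa$ on $A$.

This is clear if $u\le0$ in $O'$. Otherwise, by connectedness, some ball in $O'$ meets both $\{u>0\}$ and $\{u\le0\}$ in positive measure. This ball contains a family of parallel segments, of positive transversal measure, which join $\{u\le0\}$ to $\{u>t_0\}$ for some $t_0>0$. For $t<t_0$, each segment contains an interval of length $ct^{1/\kappa}$ on which $0<u<t$. The claim follows. The same claim holds for $O'\setminus E$.

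Given $\varphi$ as in~\eqref{almost}, apply~\eqref{swap} to $\varphi\mp\chi_A$, with $\mu=|\int\varphi|\le Cr^n$. Since $D(\chi_A)\ge0$ and $A$ is far from $B_r(x_0)$, we obtain
$$\int\varphi u+\frac12D(\varphi)\le Cr^{n(1+\kappa)}+Cr^{2n}=o(r^{n+\beta}).\qedhere$$
\end{proof}

Let $(E,u)$ be an almost minimal pair. We call a zero $x_0$ of $u$ \emph{regular} if
\begin{itemize}
\item $\beta>1$ and $\nabla u(x_0)\ne0$, or
\item $\beta\le1$ and, near $x_0$, the set $\{u=0\}$ is a $C^1$ hypersurface across which $u$ changes sign.
\end{itemize}
The other zeros are \emph{singular}, and they form a relatively closed set $\Sigma(u)$. By Theorem~\ref{boot}, near a regular point $\{u=0\}=\partial E$ is a $C^\infty$ hypersurface. So Theorems~\ref{main} and~\ref{riesz} follow from Lemma~\ref{pairs} and the next result.

\begin{proposition}\label{dim}
For every almost minimal pair, $\Sigma(u)$ is empty if $n=2$ and has Hausdorff dimension at most $n-3$ if $n\ge3$.
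\end{proposition}

\subsection{Blow-up limits}

We say that $u$ is an \emph{entire potential} of $E$ if, for every ball $B$ and every integer $j>\beta$,
\begin{equation}\label{entire}
D^j(u-K*\chi_{E\cap B})(x)=\int_{E\setminus B}D^jK(x-y)\,dy\qquad\text{for }x\in B.
\end{equation}
The pair $(E,u)$ is a \emph{global minimizer} if, in addition, $E=\{u>0\}$, the set $\{u=0\}$ is null, and
\begin{equation}\label{min}
\int\varphi u+\frac12D(\varphi)\le0\qquad\text{whenever }\varphi=\chi_{E'}-\chi_E\text{ has bounded support.}
\end{equation}
Global minimizers are almost minimal pairs in $\R^n$. Near the origin, $D^j(K*\chi_{B_T})=O(T^{\beta-j})$ as $T\to\infty$, so $0$ is an entire potential of $\R^n$. Hence $(\R^n\setminus E,-u)$ is a global minimizer whenever $(E,u)$ is.

\begin{lemma}\label{compact}
Let $(E,u)$ be an almost minimal pair, let $x_0\in\Sigma(u)$, and let $r_k\to0$. Then $|u(x)|\le C|x-x_0|^\beta$ near $x_0$. Along a subsequence, $E_k:=E_{x_0,r_k}$ converges in $L^1_{\rm loc}$ and $u_k:=u_{x_0,r_k}$ converges locally uniformly, and the limit $(E_\infty,u_\infty)$ is a global minimizer. Moreover, if $z_k\in\Sigma(u_k)$ and $z_k\to z$, then $z\in\Sigma(u_\infty)$.
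\end{lemma}

\begin{proof}
The growth bound follows from the H\"older regularity of $u$ or of $\nabla u$ if $\beta\ne1$, and from Lemma~\ref{crit}(a) if $\beta=1$. Pass to a subsequence along which $\chi_{E_k}$ converges weakly-$*$ to some $\chi_\infty$. By the growth bound and~\eqref{tail}, a further subsequence of $u_k$ converges locally uniformly to some $u_\infty$. If $\beta>1$, it converges in $C^1_{\rm loc}$.

Given a bounded set $A$ and a set $E'$, use $\chi_A(\chi_{E'}-\chi_{E_k})$ in the rescaled form of~\eqref{almost}. In the limit,
$$\int\varphi u_\infty+\frac12D(\varphi)\le0\qquad\text{for }\varphi=\chi_A(\chi_{E'}-\chi_\infty).$$
Take $A\subset\{u_\infty=0\}$. The choices $E'=\emptyset$ and $E'=\R^n$ show that both $\chi_\infty$ and $1-\chi_\infty$ vanish a.e. in $A$. Thus $\{u_\infty=0\}$ is null. By~\eqref{sign}, $E_k$ converges in $L^1_{\rm loc}$ to $E_\infty:=\{u_\infty>0\}$. Now~\eqref{min} follows from the last display, and~\eqref{entire} follows from~\eqref{tail}.

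The final assertion is clear if $\beta>1$. Let $\beta\le1$, and note that $u_\infty(z)=0$. If $z$ were regular, uniform convergence would show that $E_k$ is $\e_1$-flat in $B_\rho(z_k)$, for a small fixed $\rho$ and all large $k$. By Lemma~\ref{crit}(b), $z_k$ would be regular.
\end{proof}

The next lemma uses a monotonicity formula of Weiss type~\cite{We}, which for this problem is found in~\cite{AS}. We include the short proof.

\begin{lemma}\label{cone}
If $(E,u)$ in Lemma~\ref{compact} is a global minimizer, then $u_\infty$ is homogeneous of degree $\beta$.
\end{lemma}

\begin{proof}
Let $x_0=0$ and define
$$U(x,t):=u(x)+\int_E\Big[\big(|x-y|^2+t^2\big)^{\frac{\beta-n}2}-K(x-y)\Big]\,dy.$$
The integral is $O(t^\beta)$, so $|U(X)|\le C|X|^\beta$ near the origin. By~\eqref{entire} with $j=2$, over each ball $B$ the function $U-\Phi_{\chi_{E\cap B}}$ is smooth, even in $t$, and annihilated by ${\rm div}(t^{1-\beta}\nabla\,\cdot\,)$. Hence $\langle U,\Phi\rangle=\int_E\Phi(\cdot,0)$ for every $\Phi\in\mathscr H$ with compact support.

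If $\Phi$ vanishes outside $\overline{\BB_r}$, set $\varphi:=\chi_{\{u+\Phi(\cdot,0)>0\}}-\chi_E$. By~\eqref{dual} and~\eqref{min},
$$\EE(U+\Phi,r)-\EE(U,r)=\frac12\|\Phi\|^2-\int\varphi\,\Phi(\cdot,0)-\int\varphi u\ge0.$$
So $U$ is a minimizer in every half-ball.

Let $S$ be the upper unit hemisphere, and let $U_r(X):=r^{-\beta}U(rX)$. We compare $U$ in $\BB_r$ with the $\beta$-homogeneous extension of its values on $rS$. For a.e. $r$ this gives
$$r\frac d{dr}\big(r^{-n-\beta}\EE(U,r)\big)\ge\frac{c_0}2\int_St^{1-\beta}\big((X\cdot\nabla U_r)^2-\beta^2U_r^2\big).$$
Since $r\partial_rU_r=X\cdot\nabla U_r-\beta U_r$, the function
$$W(r):=r^{-n-\beta}\EE(U,r)-\frac{c_0\beta}2\int_St^{1-\beta}U_r^2$$
satisfies $rW'(r)\ge\frac{c_0}2\int_St^{1-\beta}(r\partial_rU_r)^2$. The growth bound shows that $W$ is bounded from below near $0$. Therefore $U_{\lambda r}-U_r\to0$ in $L^2(S,t^{1-\beta})$ as $r\to0$, for every $\lambda>0$.

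The functions $U_{r_k}$ converge locally uniformly to the function associated with $(E_\infty,u_\infty)$ by the same formula. That function is thus homogeneous, and so is its trace $u_\infty$.
\end{proof}

\subsection{Planar cones and conclusion}\label{sec:end}

In the plane we write $\gamma:=2-\beta$, so that $K=|x|^{-\gamma}$ and $\Delta K=\gamma^2|x|^{-\gamma-2}$. If $(E,u)$ is a global minimizer, then~\eqref{entire} applied to the complement of $E$ gives
\begin{equation}\label{lapl}
-\Delta u(x)=\gamma^2\int_{\R^2\setminus E}|x-y|^{-\gamma-2}\,dy\qquad\text{at density-one points of }E\text{ outside }\partial E.
\end{equation}
The main step is the following lemma, whose proof is deferred to Section~\ref{sec:sector}.

\begin{lemma}\label{sector}
Let $(E,u)$ be a global minimizer in $\R^2$, with $u$ homogeneous of degree $\beta$. Then no component of $\{u\ne0\}$ is a sector of opening at most $\pi/2$.
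\end{lemma}

\begin{lemma}\label{plane}
Under the assumptions of Lemma~\ref{sector}, the origin is a regular point.
\end{lemma}

\begin{proof}
By Lemma~\ref{sector}, the set $\{u\ne0\}$ has at most three components. Its complement is null, so up to a null set $E$ is empty, the whole plane, or a single sector. In the first two cases $u$ is affine by~\eqref{entire}. It would then be a nonzero linear function of constant sign, which is impossible. So $E$ is a sector. Passing to the complement if needed, we may assume that its opening is $\omega\ge\pi$.

Suppose that $\beta\ge1$, and write $u=r^\beta g(\theta)$. On an interval of length $\pi$ we have $g\ge0$ and, by~\eqref{lapl},
$$g''+g\le g''+\beta^2g<0.$$
Testing with the first Dirichlet eigenfunction of a slightly shorter interval shows that this is impossible.

Hence $\beta<1$. Let the sides of $E$ have directions $\xi_1,\xi_2$ and outer normals $\nu_1,\nu_2$. By~\eqref{entire} with $j=1$ and the divergence theorem,
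$$\nabla u(x)=-\sum_{j=1}^2\nu_j\int_0^\infty K(x-t\xi_j)\,dt\qquad\text{for }x\notin\partial E.$$
So $\xi_1\cdot\nabla u$ extends continuously to the first side minus the origin, where it is a nonzero multiple of $\xi_1\cdot\nu_2$. Since $u$ vanishes on that side, $\xi_1\cdot\nu_2=0$ and $E$ is a half-plane. The same formula shows that $u$ is strictly monotone in the normal direction. Thus the origin is regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dim}]
If $n=2$ and $\Sigma(u)\ne\emptyset$, we blow up twice. Lemmata~\ref{compact} and~\ref{cone} give a homogeneous global minimizer which is singular at the origin. This contradicts Lemma~\ref{plane}.

For $n\ge3$ we use Federer's dimension reduction (see~\cite[Chapter 11]{Gi}). Suppose that $\mathscr H^a(\Sigma(u))>0$ for some $a>n-3$, where $\mathscr H^a$ is the Hausdorff measure and $\mathscr H^a_\infty$ the Hausdorff content. At $\mathscr H^a$-a.e. $x_0\in\Sigma(u)$ we have
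$$\limsup_{r\to0}\,r^{-a}\mathscr H^a_\infty\big(\Sigma(u)\cap B_r(x_0)\big)>0.$$
By the last assertion of Lemma~\ref{compact}, at such a point some blow-up limit again has a singular set of positive $\mathscr H^a$ measure. After two such steps the limit is homogeneous.

Suppose that this limit is invariant under translations along a subspace $T$ with $\dim T<a$. We can then repeat the step at a point $x_0\notin T$. By homogeneity, the new limit is invariant along $T+\R x_0$. After finitely many steps we obtain a homogeneous global minimizer $(E_*,u_*)$ which is singular at $0$ and which, after a rotation, depends only on $(x_1,x_2)$. Write $E_*=E_0\times\R^{n-2}$.

The integral of $K$ over the last $n-2$ variables is $c\,|(x_1,x_2)|^{\beta-2}$, with $0<c<\infty$. By Fubini's theorem, $u_*/c$ is an entire potential of $E_0$ in the plane. Next apply~\eqref{min} to $\varphi_0(x_1,x_2)\chi_{(-\ell,\ell)^{n-2}}(x_3,\dots,x_n)$, divide by $(2\ell)^{n-2}$, and let $\ell\to\infty$. By dominated convergence, $(E_0,u_*/c)$ satisfies~\eqref{min} in the plane. So it is a homogeneous global minimizer which is singular at the origin, contradicting Lemma~\ref{plane}.
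\end{proof}

\subsection{Exclusion of narrow sectors}\label{sec:sector}

It remains to prove Lemma~\ref{sector}. Suppose that $u>0$ in the sector $S:=\{|\theta|<\omega/2\}$ and $u=0$ on $\partial S$, where $\omega\le\pi/2$. The case $u<0$ is symmetric. We bound $u$ in $S$ by an explicit function, and then show that removing two thin layers from $S$ violates~\eqref{min}. Put
$$I=I(\gamma):=\int_0^{\pi/2}(\cos t)^\gamma\,dt=\frac12\int_\R(1+z^2)^{-\frac\gamma2-1}\,dz,$$
and note that $I(0)=\pi/2$ and $I(1)=1$. Each expression below with denominator $1-\beta$ has a numerator which is analytic in $\beta$ and vanishes at $\beta=1$. For $\beta=1$ it is understood as the limit.

\subsubsection{A barrier}

Let $d_1,d_2$ be the distances to the two lines that bound $S$. The complement of $E$ lies in the union of two half-planes, so~\eqref{lapl} gives
$$-\Delta u\le2\gamma I\,(d_1^{-\gamma}+d_2^{-\gamma})\qquad\text{in }S.$$
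The function
$$\bar u:=\frac{2\gamma I}{\beta(1-\beta)}\left(d_1^\beta+d_2^\beta-(|x|\sin\omega)^\beta\,\frac{\cos(\beta\theta)}{\cos(\beta\omega/2)}\right)$$
satisfies the same relation with equality, and it vanishes on $\partial S$. Thus $u-\bar u=|x|^\beta g(\theta)$, where $g''+\beta^2g\ge0$ and $g(\pm\omega/2)=0$. Since $\omega<\pi/\beta$, the maximum principle gives $u\le\bar u$ in $S$.

Let $\xi_1,\xi_2$ be the directions of the two sides. Near the first side we use the Cartesian coordinates $r:=x\cdot\xi_1$ and $t:=d_1$, in which $d_2=r\sin\omega-t\cos\omega$. A Taylor expansion gives, locally uniformly in $r>0$,
\begin{equation}\label{expu}
\bar u=\frac{2\gamma I}{1-\beta}\Big(\frac{t^\beta}\beta-\mu\,r^{\beta-1}t\Big)+O(t^2),\qquad\mu:=(\sin\omega)^{\beta-1}\frac{\cos(\gamma\omega/2)}{\cos(\beta\omega/2)}.
\end{equation}

\subsubsection{Removing two layers}

Fix $0\le\phi\in C_c^\infty((0,\infty))$. Let $A_1:=\{0<t<\e\phi(r)\}$, and let $A_2$ be its mirror image along the second side. For small $\e$ these are disjoint subsets of $S$. Taking $\varphi=-\chi_{A_1\cup A_2}$ in~\eqref{min}, we get
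\begin{equation}\label{test}
\int_{A_1}\int_{A_1}K(x-y)\,dx\,dy+\int_{A_1}\int_{A_2}K(x-y)\,dx\,dy\le2\int_{A_1}\bar u.
\end{equation}
We expand this inequality to order $\e^2$.

For $x=(r,t)\in A_1$, compare $A_1$ with the rectangle $Q_r:=(0,2r)\times(0,\e\phi(r))$. Since $\phi$ is Lipschitz and $\gamma<2$, dominated convergence gives
\begin{multline*}
\int_{A_1}\Big(K*\chi_{A_1}-K*\chi_{Q_r}\Big)(r,t)\,dr\,dt\\
=\e^2\int_0^\infty\!\!\int_0^\infty\phi(r)\,\frac{\phi(\rho)-\phi(r)\chi_{\{\rho<2r\}}}{|r-\rho|^\gamma}\,d\rho\,dr+o(\e^2).
\end{multline*}
For the rectangle we use the identity
$$\int_{-r}^r\frac{dz}{(z^2+t^2)^{\gamma/2}}=\frac{2\big(\gamma I|t|^{\beta-1}-r^{\beta-1}\big)}{1-\beta}+\int_{|z|>r}\Big(\frac1{|z|^\gamma}-\frac1{(z^2+t^2)^{\gamma/2}}\Big)\,dz.$$
For $\gamma>1$ it follows from $\int_\R(1+z^2)^{-\gamma/2}dz=2\gamma I/(\gamma-1)$, and it extends to $\gamma\in(0,2)$ by analyticity. The last integral is $O(t^2)$. We integrate the identity twice in the transversal variable and use~\eqref{expu}. The terms of order $\e^{1+\beta}$ cancel, and we are left with
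$$\int_0^{\e\phi(r)}\big(K*\chi_{Q_r}-2\bar u\big)(r,t)\,dt=-2\Theta\,r^{\beta-1}\e^2\phi(r)^2+O(\e^3),\qquad\Theta:=\frac{1-\gamma I\mu}{1-\beta}.$$
Finally, $|r\xi_1-\rho\xi_2|^2\le r^2+\rho^2$ because $\omega\le\pi/2$. Dividing~\eqref{test} by $\e^2$ and letting $\e\to0$, we obtain
\begin{multline*}
\int_0^\infty\phi(r)\int_0^\infty\left(\frac{\phi(\rho)-\phi(r)\chi_{\{\rho<2r\}}}{|r-\rho|^\gamma}+\frac{\phi(\rho)}{(r^2+\rho^2)^{\gamma/2}}\right)d\rho\,dr\\
\le2\Theta\int_0^\infty r^{\beta-1}\phi(r)^2\,dr.
\end{multline*}

Now take $\phi(r):=r^{-\beta/2}\psi(\ell^{-1}\log r)$, where $0\le\psi\in C_c^\infty(\R)$ is not identically zero. Substitute $\rho=r\tau$, divide by $\ell$, and let $\ell\to\infty$. By dominated convergence,
\begin{equation}\label{stab}
J_1+J_2\le2\Theta,
\end{equation}
where
$$J_1:=\int_0^\infty\frac{\tau^{-\beta/2}-\chi_{\{\tau<2\}}}{|1-\tau|^\gamma}\,d\tau,\qquad J_2:=\int_0^\infty\frac{\tau^{-\beta/2}}{(1+\tau^2)^{\gamma/2}}\,d\tau.$$

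\subsubsection{Comparison of the constants}

In $J_1$, remove the interval $(1-\e,1+\e)$. On $\tau>1+\e$, substitute $1/\tau$ for $\tau$ in the term containing $\tau^{-\beta/2}$, and $2-\tau$ for $\tau$ in the other term. The two new endpoints differ by $O(\e^2)$, which causes an error $O(\e^{2-\gamma})$. Letting $\e\to0$ and using $\tau^{-\beta/2}-1\ge\frac\beta2(1-\tau)$, we find
$$J_1=2\int_0^1\frac{\tau^{-\beta/2}-1}{(1-\tau)^\gamma}\,d\tau\ge\beta\int_0^1(1-\tau)^{\beta-1}\,d\tau=1.$$
The mean of $\log(\sin t\cos t)$ on $(0,\pi/2)$ is $-2\log2$. So Jensen's inequality gives
$$J_2=\int_0^{\pi/2}(\sin t\cos t)^{-\beta/2}\,dt\ge\frac\pi2\,2^\beta\ge\frac\pi2(1+\beta\log2)>\frac32+\beta.$$
Therefore~\eqref{stab} implies
\begin{equation}\label{lower}
\Theta>\frac54+\frac\beta2.
\end{equation}

On the other hand,
$$\frac{\partial}{\partial\omega}\log\mu=(\beta-1)\cot\omega+\frac\beta2\tan\frac{\beta\omega}2-\frac\gamma2\tan\frac{\gamma\omega}2$$
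has the sign of $\beta-1$ for $\omega\le\pi/2$. Hence $\Theta$ is nondecreasing in $\omega$. Evaluating it at $\omega=\pi/2$, we get
$$\Theta\le\frac{1-p(\gamma)}{\gamma-1}+p(\gamma)\,\frac{1-I(\gamma)}{\gamma-1},\qquad p(\gamma):=\gamma\cot\frac{\pi\gamma}4.$$
Set $a:=\pi/2-1$. The function $p$ is concave and nonnegative on $(0,2]$, with $p(1)=1$, $p(2)=0$ and $p'(1)=-a$. So the first quotient is at most $1$, and $p(\gamma)\le1+a(\beta-1)$. The function $I$ is convex, with $I(0)-I(1)=a$, so the second quotient is at most $a$. Since $a^2<1/3$, we conclude that
$$\Theta\le1+a(1-a)+a^2\beta\le\frac54+\frac\beta3.$$
This contradicts~\eqref{lower}. Lemma~\ref{sector} is proved, and with it Theorems~\ref{main} and~\ref{riesz}.\qed

\begin{thebibliography}{99}

\bibitem{Ab} N. Abatangelo, \emph{Large $s$-harmonic functions and boundary blow-up solutions for the fractional Laplacian}, Discrete Contin. Dyn. Syst. 35 (2015), 5555--5607.

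\bibitem{AS} M. Allen and M. Smit Vega Garcia, \emph{The fractional unstable obstacle problem}, Nonlinear Anal. 193 (2020), 111459.

\bibitem{AW} J. Andersson and G. S. Weiss, \emph{Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem}, J. Differential Equations 228 (2006), 633--640.

\bibitem{BFV} B. Barrios, A. Figalli and E. Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 609--639.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{CCG} A. Castro, D. C\'ordoba and J. G\'omez-Serrano, \emph{Existence and regularity of rotating global solutions for the generalized surface quasi-geostrophic equations}, Duke Math. J. 165 (2016), 935--984.

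\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem{FV} A. Figalli and E. Valdinoci, \emph{Regularity and Bernstein-type results for nonlocal minimal surfaces}, J. Reine Angew. Math. 729 (2017), 263--273.

\bibitem{Gi} E. Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao, \emph{Symmetry in stationary and uniformly rotating solutions of active scalar equations}, Duke Math. J. 170 (2021), 2957--3038.

\bibitem{GLL} M. d. M. Gonz\'alez, K.-A. Lee and T. Lee, \emph{Optimal configuration and symmetry breaking phenomena in the composite membrane problem with fractional Laplacian}, J. Differential Equations 274 (2021), 1165--1208.

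\bibitem{HH} Z. Hassainia and T. Hmidi, \emph{On the V-states for the generalized quasi-geostrophic equations}, Comm. Math. Phys. 337 (2015), 321--377.

\bibitem{MW} R. Monneau and G. S. Weiss, \emph{An unstable elliptic free boundary problem arising in solid combustion}, Duke Math. J. 136 (2007), 321--341.

\bibitem{Ov} E. A. Overman II, \emph{Steady-state solutions of the Euler equations in two dimensions II. Local analysis of limiting V-states}, SIAM J. Appl. Math. 46 (1986), 765--800.

\bibitem{Si} L. Silvestre, \emph{H\"older estimates for solutions of integro-differential equations like the fractional Laplace}, Indiana Univ. Math. J. 55 (2006), 1155--1174.

\bibitem{To} J. F. Toland, \emph{A duality principle for non-convex optimisation and the calculus of variations}, Arch. Rational Mech. Anal. 71 (1979), 41--61.

\bibitem{Tu} B. Turkington, \emph{Corotating steady vortex flows with $N$-fold symmetry}, Nonlinear Anal. 9 (1985), 351--369.

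\bibitem{We} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. 9 (1999), 317--326.

\end{thebibliography}

\end{document}
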